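\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1.3in,right=1.3in,top=1.2in,bottom=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{geoset}[theorem]{Geometric Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

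\title[Accumulation of spectral gaps]{Accumulation of spectral gaps on universal covers of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that the spectrum of the Laplacian on the universal cover of a closed Riemannian manifold need not have band structure. More precisely, in every dimension $n\geqslant 4$ we construct a closed manifold with metabelian fundamental group, together with a $C^0$-open set of smooth metrics, for which this spectrum has infinitely many gaps in a bounded interval. No such example exists in lower dimensions. The proof has two parts. We first find an element of a group algebra whose spectral gaps accumulate, and continue to do so after every small perturbation in a weighted $l^1$-algebra. We then realize weighted Cayley graph Laplacians by Riemannian metrics, up to errors that are small in the same algebra.
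\end{abstract}

\maketitle

\section{Introduction}

A basic consequence of Floquet--Bloch theory is that the spectrum of a periodic elliptic operator on Euclidean space has \emph{band structure}, that is, it is a locally finite union of closed intervals, some of which may be points. Equivalently, each bounded interval contains only finitely many spectral gaps.

Let $(M,g)$ be a closed Riemannian manifold with fundamental group $\Gamma$, and let $\widetilde\Delta_g$ be the Laplacian on $L^2$-functions on the universal cover $\widetilde M$. If $\Gamma$ is not virtually abelian, Floquet--Bloch theory is replaced by the reduced group $C^*$-algebra $C_r^*(\Gamma)$. Each gap of $\spec(\widetilde\Delta_g)$ determines a projection in the stabilization of this algebra. Sunada \cite{Sunada} and Br\"uning--Sunada \cite{BruningSunada} deduced that the spectrum has band structure whenever $\Gamma$ has the Kadison property, which says that the traces of nonzero projections are bounded away from zero. This property holds, for example, for virtually torsion-free groups satisfying the Baum--Connes conjecture with coefficients. It fails when $\Gamma$ has finite subgroups of unbounded order. However, projections of small trace need not arise from gaps of a differential operator, so the following question remains.

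\begin{question}\label{q:main}
Does $\spec(\widetilde\Delta_g)$ have band structure for every closed Riemannian manifold $(M,g)$?
\end{question}

Our main theorem answers this question negatively. We write $|X|$ for the Lebesgue measure of a set $X\subset\R$.

\begin{theorem}\label{thm:main}
For every $n\geqslant 4$, there exist a closed $n$-dimensional manifold $M$ with metabelian fundamental group and a nonempty set of smooth metrics on $M$, open in the $C^0$-topology, with the following property. For each metric $g$ in this set, there is $\lambda_*>0$ such that
\begin{enumerate}
\item $\lambda_*$ is a limit of points of $\spec(\widetilde\Delta_g)$ smaller than $\lambda_*$;
\item $|\spec(\widetilde\Delta_g)\cap[\lambda_*-\delta,\lambda_*]|=o(\delta)$ as $\delta\to0$.
\end{enumerate}
In particular, $\spec(\widetilde\Delta_g)$ has infinitely many gaps in $[0,\lambda_*]$.
\end{theorem}

The bound $n\geqslant4$ is optimal (cf.\ Remark \ref{rk:low}). Since the set of metrics is open, band structure cannot be recovered by choosing a generic metric. We do not claim that the spectrum is a Cantor set.

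Let us compare Theorem \ref{thm:main} with earlier work. Post \cite{Post} and Lled\'o--Post \cite{LledoPost} constructed coverings of closed manifolds with at least any prescribed finite number of gaps. Lott \cite{Lott} constructed a noncompact surface of finite area whose essential spectrum has infinitely many gaps, and Schoen--Tran \cite{SchoenTran} produced gaps on general noncompact manifolds. Helffer--Sj\"ostrand \cite{HS} obtained Cantor spectra for Harper's equation and related magnetic operators, which are invariant only under a projective group action. The result closest to ours is due to Grigorchuk--Simanek \cite{GS}, who exhibited a Cayley graph of the lamplighter group with infinitely many spectral gaps. That group is not finitely presented, and their proof is an exact computation. Approximating a graph Laplacian in norm retains only finitely many of its gaps, so their result does not pass to manifolds. To the best of our knowledge, no normal Riemannian covering of a closed manifold without band structure was previously known.

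What we need is an example in which infinitely many gaps survive perturbation. For a group $\Gamma$ with word length $\ell$ and for $K\geqslant0$, let $l^1_K(\Gamma)\subset C_r^*(\Gamma)$ be the Banach algebra with norm
\[
\|a\|_{1,K}=\sum_{\gamma\in\Gamma}e^{K\ell(\gamma)}|a(\gamma)|.
\]
We call a map $R$ from a disc $\{|z|<b\}$ to $l^1_K(\Gamma)$ \emph{$(K,\varepsilon)$-small} if it is holomorphic, $\|R(z)\|_{1,K}\leqslant\varepsilon$ for all $z$, and $R(z)$ is self-adjoint with real coefficients when $z$ is real. A \emph{weighted Laplacian} is an element
\[
L=\sum_{s\in S}c_s(2-s-s^{-1}),
\]
where $S$ is a finite generating set not containing the identity and all $c_s>0$.

\begin{theorem}\label{thm:discrete}
There exist a finitely presented metabelian group $\Gamma$, a weighted Laplacian $L$ on $\Gamma$ and constants $c,K,\varepsilon>0$ such that the following holds. If $R$ is $(K,\varepsilon)$-small on $\{|z|<2\}$ and
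\[
\Sigma=\big\{z\in[-\tfrac12,\tfrac12]: c-L-z+R(z)\text{ is not invertible in }C_r^*(\Gamma)\big\},
\]
then some $E_*\in(-\frac12,\frac12)$ is a limit of points of $\Sigma$ smaller than $E_*$, and $|\Sigma\cap[E_*-\delta,E_*]|=o(\delta)$. The same holds with $L-c$ in place of $c-L$, for a different choice of $\Gamma$, $L$ and $c$.
\end{theorem}

Our next theorem transfers statements of this kind to manifolds.

\begin{theorem}\label{thm:realize}
Let $L$ be a weighted Laplacian on a finitely presented group $\Gamma$, and let $n\geqslant4$. There is a closed $n$-dimensional manifold $M$ with $\pi_1(M)=\Gamma$ such that the following holds. For all $K,\varepsilon,b>0$, there exist $\kappa>0$ and a nonempty $C^0$-open set of smooth metrics $g$ on $M$, each of which admits a $(K,\varepsilon)$-small map $R$ on $\{|z|<b\}$ with
\[
\kappa z\in\spec(\widetilde\Delta_g)\iff L-z+R(z)\text{ is not invertible in }C_r^*(\Gamma)
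\]
for all $z\in(-b,b)$.
\end{theorem}

Let us briefly describe the proof of Theorem \ref{thm:discrete}. The group has the form $V\rtimes\Z^6$, where $V$ is an infinite vector space over $\F_2$. It is modeled on Baumslag's group \cite{Baumslag} and Ledrappier's shift \cite{Ledrappier}. A group of this type was used to disprove a form of the strong Atiyah conjecture in \cite{GLSZ}. As in \cite{GS}, the Fourier transform on $V$ turns $c-L$ into a family of discrete Schr\"odinger operators, here on $\Z^6$. One member of the family has a single potential well, whose bound state has energy $E_*$. If the surroundings of a well first differ from this model at distance $r$, then its energy moves by at least $\mu^{3r}/17$, where $\mu$ is the hopping amplitude. The relations of the group force all other wells to be at distance at least $5r$, so tunneling changes the energy only by $O(\mu^{4r})$. There are only exponentially many possible surroundings at this scale. For small $\mu$, they are too few to fill an interval next to $E_*$. A one-dimensional relative of this mechanism is the accumulation of hyperbolic components at a heteroclinic connection, found by Avila--Bochi--Yoccoz \cite{ABY}.

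The remaining sections are arranged as follows. In Section \ref{sec:group}, we construct the group and establish its combinatorial properties. In Section \ref{sec:gaps}, we prove Theorem \ref{thm:discrete}. In Section \ref{sec:manifold}, we prove Theorem \ref{thm:realize} and deduce Theorem \ref{thm:main}.

\section{A finitely presented metabelian group}\label{sec:group}

In this section, we define the group and study the characters of its abelian normal subgroup.

\subsection{Construction of the group}
Let $Q=\Z^6$, with standard basis $e_1,\dots,e_6$ and norm $|x|=\sum|x_i|$. We write $T^x$ for the element of $\F_2[Q]$ corresponding to $x\in Q$. Set $N=80$. For each triple $\alpha=(i,j,\sigma)$ with $i\ne j$ and $\sigma=\pm1$, let $V_\alpha$ be the quotient of $\F_2[Q]$ by the relations
\begin{equation}\label{eq:relations}
1+T^{\sigma e_i+Ne_j}+T^{3\sigma e_i+2Ne_j}=0,\qquad T^{e_k}=1\quad(k\neq i,j).
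\end{equation}
Denote its unit by $1_\alpha$. We define
\[
V=\bigoplus_\alpha V_\alpha\quad\text{and}\quad\Gamma=V\rtimes Q,
\]
where conjugation by $x\in Q$ acts on $V$ as multiplication by $T^x$.

\begin{proposition}\label{prop:fp}
The group $\Gamma$ is finitely presented.
\end{proposition}
\begin{proof}
For a nonzero homomorphism $\chi\colon Q\to\R$, put $Q_\chi=\{x:\chi(x)\geqslant0\}$. By the theorem of Bieri--Strebel \cite{BieriStrebel}, it suffices to show that for every such $\chi$, the module $V$ is finitely generated over $\Z[Q_\chi]$ or over $\Z[Q_{-\chi}]$.

Call $\chi$ bad for $\alpha$ if $V_\alpha$ is not finitely generated over $\Z[Q_\chi]$. Suppose that $1_\alpha$ is a sum of monomials $T^x$ with $\chi(x)>0$. Multiplying any monomial by a high power of this sum, we see that $1_\alpha$ generates $V_\alpha$ over $\Z[Q_\chi]$. Therefore, if $\chi$ is bad for $\alpha$, then $\chi(e_k)=0$ for $k\ne i,j$, and $\chi$ attains its minimum on the triangle with vertices
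\[
0,\quad \sigma e_i+Ne_j,\quad 3\sigma e_i+2Ne_j
\]
along a whole side. It follows that $\chi(e_i)$ and $\chi(e_j)$ are both nonzero, and that $-\chi(e_j)/\chi(e_i)$ is one of $\sigma/N$, $2\sigma/N$ and $3\sigma/2N$, according to the side. These numbers are distinct and have absolute value less than $1$. Hence the line $\R\chi$ determines both $\alpha$ and the side. The triangle is nondegenerate, so $\chi$ and $-\chi$ cannot both attain their minima on that side. Thus one of $\pm\chi$ is not bad for any $\alpha$.
\end{proof}

\subsection{Configurations and wells}
Let $\Omega=\operatorname{Hom}(V,\F_2)$, a compact space whose elements we call \emph{configurations}. For $\omega\in\Omega$ and $\alpha=(i,j,\sigma)$, the value $\omega(T^x1_\alpha)$ depends only on
\[
(s,t)=(\sigma x_i,x_j)\in\Z^2,
\]
and we denote it by $\omega_\alpha(s,t)$. In this way, a configuration is the same as a choice, for each $\alpha$, of a solution $w\colon\Z^2\to\F_2$ of
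\begin{equation}\label{eq:rec}
w(s,t)+w(s+1,t+N)+w(s+3,t+2N)=0.
\end{equation}
Let $\Pi$ be the strip $\{(s,t)\in\Z^2:-N\leqslant t<N\}$.

\begin{lemma}\label{lemma:strip}
Every function $\Pi\to\F_2$ extends uniquely to a solution $w$ of \eqref{eq:rec}. The value $w(s,t)$ depends only on the values at points $(s',t')\in\Pi$ with $|s'-s|\leqslant 2|t|/N+2$. If $w^*$ is the extension of the characteristic function of $(0,0)$, then every other point of the support of $w^*$ satisfies
\begin{equation}\label{eq:support}
st>0\quad\text{and}\quad|s|\leqslant 2|t|/N.
\end{equation}
\end{lemma}
\begin{proof}
The equations \eqref{eq:rec} are equivalent to the recursion
\[
w(s,t)=\begin{cases}
w(s-2,t-N)+w(s-3,t-2N)&\text{if }t\geqslant N,\\
w(s+1,t+N)+w(s+3,t+2N)&\text{if }t<-N.
\end{cases}
\]
Each step moves $s$ and $t$ in the same direction, and the change in $s$ is at most $2/N$ times the change in $t$. The recursion reaches $\Pi$ after $t$ has changed by at most $|t|+N$. All the assertions follow.
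\end{proof}

Let $\omega^*$ be the configuration with $\omega^*_\alpha=w^*$ for all $\alpha$. Put $Y=\{(s,t)\in\Pi:|s|\leqslant N\}$. Let $S_V\subset V$ be the finite set consisting of the elements
\[
1_\alpha\quad\text{and}\quad(1+T^{\sigma se_i+te_j})1_\alpha,\qquad (s,t)\in Y\setminus\{(0,0)\},
\]
for all $\alpha=(i,j,\sigma)$. Note that $\omega^*(v)=1$ for every $v\in S_V$.

\begin{definition}
A point $x\in Q$ is a \emph{well} of $\omega$ if $\omega(T^xv)=1$ for all $v\in S_V$. Let $\cU$ be the compact set of configurations that have a well at $0$. Equivalently, $\omega\in\cU$ if $\omega_\alpha=w^*$ on $Y$ for all $\alpha$. The \emph{depth} $r(\omega)$ of $\omega\in\cU$ is the least $r\geqslant1$ such that some $\omega_\alpha$ differs from $w^*$ at a point of $\Pi$ with $|s|=N+r$. We set $r(\omega^*)=\infty$.
\end{definition}

By Lemma \ref{lemma:strip}, every positive integer occurs as a depth, only $\omega^*$ has infinite depth, and $\omega\to\omega^*$ as $r(\omega)\to\infty$. The same lemma shows that for $\omega\in\cU$,
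\begin{equation}\label{eq:deviate}
\omega_\alpha(s,t)\ne w^*(s,t)\quad\Longrightarrow\quad N+r(\omega)\leqslant|s|+2|t|/N+2.
\end{equation}

\begin{proposition}\label{prop:wells}
Let $\omega\in\cU$ have depth $r$.
\begin{enumerate}
\item Every well $x\neq0$ of $\omega$ satisfies $|x|\geqslant5r$. In particular, $\omega^*$ has only one well.
\item If $v\in S_V$, $\omega(T^xv)=0$ and $\omega^*(T^xv)=1$, then $|x|\geqslant 5r$.
\item If $r<\infty$, then there are $v\in S_V$ and $x\in Q$ with $|x|=r$ such that $\omega(T^xv)=1$ and $\omega^*(T^xv)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Choose $i$ with $|x_i|\leqslant|x|/6$, then $j\ne i$ with $x_j\ne0$, and then $\sigma$ with $\sigma x_ix_j\leqslant0$. At the point $(\sigma x_i,x_j)$, we have $\omega_\alpha=1$ because $x$ is a well, and $w^*=0$ by \eqref{eq:support}. Thus \eqref{eq:deviate} gives $r\leqslant|x|/6+|x|/40\leqslant|x|/5$.

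(2) Let $v\in V_\alpha$ and $p=(\sigma x_i,x_j)$. Then $\omega(T^xv)$ is either $\omega_\alpha(p)$ or $\omega_\alpha(p)+\omega_\alpha(p+y)$ for some $y\in Y$. Among these one or two points, there is a point $p_1=(s_1,t_1)$ where $w^*=1$ and a point $p_2=(s_2,t_2)$ where $\omega_\alpha\ne w^*$. We have
\[
|s_1|\leqslant2|t_1|/N,\qquad|s_2|\leqslant|s_1|+N,\qquad|t_1|,|t_2|\leqslant|x|+N.
\]
Applying \eqref{eq:deviate} at $p_2$, we obtain $r\leqslant4|x|/N+6$.

We claim that $|x|\geqslant N/2$. Suppose not. We have $p\ne0$, since otherwise $T^xv=v$ and $\omega(v)=1$. Then $w^*(p)=0$ by \eqref{eq:support}, and $\omega_\alpha(p)=w^*(p)$ by \eqref{eq:deviate}. Hence $p_1=p_2=p+y$, and \eqref{eq:deviate} gives $N+r\leqslant4|t_1|/N+2\leqslant8$, which is absurd. This proves the claim. Therefore $r\leqslant16|x|/N=|x|/5$.

(3) Suppose that $\omega_\alpha$ differs from $w^*$ at $(\pm(N+r),t)\in\Pi$. Take $x=\pm\sigma re_i$, and let $v$ correspond to $(\pm N,t)\in Y$. Both $\omega_\alpha$ and $w^*$ vanish at $(\pm r,0)$, while their values at $(\pm(N+r),t)$ are $1$ and $0$ respectively.
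\end{proof}

\begin{lemma}\label{lemma:count}
There is $C_0>1$ such that for every $k\geqslant1$, the configurations have at most $C_0^k$ distinct restrictions to the set $\{T^xv:|x|<k,\ v\in S_V\}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:strip}, the restriction is determined by the values of the finitely many functions $\omega_\alpha$ at the $O(k)$ points of $\Pi$ with $|s|\leqslant2k+2N$.
\end{proof}

\section{Spectral gaps and weighted $l^1$-perturbations}\label{sec:gaps}

In this section, we prove Theorem \ref{thm:discrete}.

\subsection{A family of Schr\"odinger operators}\label{subsec:family}
Equip $\Gamma$ with the generating set $S=S_V\cup\{e_1,\dots,e_6\}$ and the corresponding word length $\ell$. Let $H$ be the cardinality of $S_V$, and put $\Lambda=H+2$. Fix $\mu>0$ with
\begin{equation}\label{eq:constants}
\mu\leqslant10^{-20},\qquad 16\Lambda^2\mu\leqslant1,\qquad C_0^5\mu<1,
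\end{equation}
and define $K$ and $\varepsilon$ by $e^K=13(\Lambda/\mu)^3$ and $\varepsilon=1/100$. There are at most $12^j$ points of $Q$ with $|x|=j$, so for all $k\geqslant1$,
\begin{equation}\label{eq:tail}
\sum_{|x|\geqslant5k}4(32\mu)^{|x|}\leqslant8(384\mu)^{5k}\leqslant\mu^{4k}.
\end{equation}
In the complex group algebra of $\Gamma$, set
\[
L=\sum_{v\in S_V}\frac{1-v}{2}+\mu\sum_{i=1}^6(2-e_i-e_i^{-1}),\qquad c=H+12\mu.
\]
The elements of $S_V$ have order two, so $L$ is a weighted Laplacian.

Each configuration $\omega$ defines a unitary representation $\pi_\omega$ of $\Gamma$ on $l^2(Q)$ by
\[
(\pi_\omega(v)u)(x)=(-1)^{\omega(T^xv)}u(x),\qquad(\pi_\omega(e_i)u)(x)=-u(x+e_i).
\]
Up to conjugation by the function $(-1)^{|x|}$, this is the representation induced from the character $(-1)^\omega$ of $V$. Hence the regular representation is the direct integral of the $\pi_\omega$. Since $\Gamma$ is amenable, each $\pi_\omega$ extends to $C_r^*(\Gamma)$. Consequently, an element of $C_r^*(\Gamma)$ is invertible if and only if its images under all $\pi_\omega$ are invertible with uniformly bounded inverses.

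Fix a $(K,\varepsilon)$-small map $R$ on $\{|z|<2\}$, and put $A(z)=c-L-z+R(z)$. Then
\[
\pi_\omega(A(z))=W_\omega-z-\mu\mathcal A+\pi_\omega(R(z)),
\]
where $\mathcal A$ is the adjacency operator of $\Z^6$ and
\[
W_\omega(x)=\#\{v\in S_V:\omega(T^xv)=0\}.
\]
The zeros of $W_\omega$ are exactly the wells. Let $P_\omega$ be the orthogonal projection onto the functions supported on the wells. For $z\in[-\frac12,\frac12]$, define
\[
B_\omega(z)=\pi_\omega(A(z))+P_\omega=D_\omega-\mu\mathcal A+\pi_\omega(R(z)),
\]
where $D_\omega=\max(W_\omega,1)-z$. This is a real symmetric operator with $B_\omega(z)\geqslant1/4$. We denote its inverse by $G_\omega(z)$.

\subsection{Estimates of Green's functions}
The coefficients of $R$ may have either sign. The next lemma shows that the Green's function is nevertheless positive.

\begin{lemma}\label{lemma:green}
Let $\omega\in\cU$, $z\in[-\frac12,\frac12]$ and $u=G_\omega(z)\delta_0$. Then for all $x,y\in Q$,
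\[
0<u(x)\leqslant4(32\mu)^{|x|},\qquad u(y)\geqslant(\mu/\Lambda)^{|x-y|}u(x),\qquad u(0)\geqslant(\tfrac98-z)^{-1}>\tfrac12.
\]
\end{lemma}
\begin{proof}
For $q\in[-\frac18,\frac18]^Q$, we have $\frac38\leqslant D_\omega+q\leqslant\Lambda$. Put
\[
u_q=(D_\omega+q-\mu\mathcal A)^{-1}\delta_0=\sum_{k\geqslant0}\big((D_\omega+q)^{-1}\mu\mathcal A\big)^k(D_\omega+q)^{-1}\delta_0.
\]
The $k$-th term is nonnegative, supported in $\{|x|\leqslant k\}$ and bounded by $\frac83(32\mu)^k$. Moreover,
\[
(D_\omega+q)(y)\,u_q(y)=\delta_0(y)+\mu\sum_{|x-y|=1}u_q(x).
\]
It follows that $u_q$ satisfies all the inequalities in the statement.

The operator $\pi_\omega(\gamma)$ is a translation by a vector of norm at most $\ell(\gamma)$, multiplied by signs. Thus the second inequality gives
\[
|\pi_\omega(R(z))u_q|\leqslant\|R(z)\|_{1,K}\,u_q\leqslant\tfrac18u_q.
\]
Therefore $q\mapsto(\pi_\omega(R(z))u_q)/u_q$ maps $[-\frac18,\frac18]^Q$ to itself. This map is continuous in the product topology, because each $u_q(x)$ is positive and is a uniform limit of continuous functions of finitely many coordinates of $q$. By the Schauder--Tychonoff theorem, it has a fixed point $q$. For this $q$, we have $B_\omega(z)u_q=\delta_0$, and hence $u=u_q$.
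\end{proof}

For $\omega\in\cU$, we define
\[
m_\omega(z)=\langle G_\omega(z)\delta_0,\delta_0\rangle.
\]

\begin{lemma}\label{lemma:compare}
Let $\omega,\omega'\in\cU$ and $z\in[-\frac12,\frac12]$.
\begin{enumerate}
\item If $\omega(T^xv)=\omega'(T^xv)$ for all $v\in S_V$ and $|x|<5k$, where $k\geqslant1$, then $|m_\omega(z)-m_{\omega'}(z)|\leqslant\Lambda\mu^{8k}$.
\item If $\omega$ has finite depth $r$, then $m_\omega(z)-m_{\omega^*}(z)\geqslant\mu^{3r}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $u=G_\omega(z)\delta_0$ and $u'=G_{\omega'}(z)\delta_0$. Let $Z$ be the set of $x\in Q$ such that $\omega(T^xv)\ne\omega'(T^xv)$ for some $v\in S_V$.

Let $\gamma\in\Gamma$ have length $j$. Writing $\gamma$ as a word, we see that the sign occurring in $(\pi_\omega(\gamma)u')(x)$ is determined by the values $\omega(T^yv)$ with $v\in S_V$ and $|y-x|\leqslant j$. Hence $(\pi_\omega(\gamma)-\pi_{\omega'}(\gamma))u'$ is supported within distance $j$ of $Z$. A ball of radius $j$ in $Q$ has at most $13^j$ points, so Lemma \ref{lemma:green} gives
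\[
\big|\langle u,(\pi_\omega(\gamma)-\pi_{\omega'}(\gamma))u'\rangle\big|\leqslant2\cdot13^j(\Lambda/\mu)^{3j}\sum_{y\in Z}u(y)u'(y).
\]
By the resolvent identity, $m_\omega-m_{\omega'}=\langle u,(B_{\omega'}-B_\omega)u'\rangle$. Our choice of $K$ now yields
\begin{equation}\label{eq:compare}
\Big|m_\omega-m_{\omega'}-\sum_{y\in Z}(D_{\omega'}-D_\omega)(y)\,u(y)u'(y)\Big|\leqslant2\varepsilon\sum_{y\in Z}u(y)u'(y).
\end{equation}
We have $|D_{\omega'}-D_\omega|\leqslant H$, and $\sum_{|y|\geqslant5k}u(y)u'(y)\leqslant\mu^{8k}$ by \eqref{eq:tail}. This proves (1).

For (2), take $\omega'=\omega^*$. Let $y\in Z$ with $|y|<5r$. Then $y\ne0$, so $y$ is not a well of either configuration by Proposition \ref{prop:wells}(1). Proposition \ref{prop:wells}(2) therefore gives $(D_{\omega^*}-D_\omega)(y)\geqslant1$. By Proposition \ref{prop:wells}(3), the set $Z$ contains a point of norm $r$, and at this point $uu'\geqslant\frac14(\mu/\Lambda)^{2r}$. From \eqref{eq:compare} and \eqref{eq:constants}, we conclude that
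\[
m_\omega-m_{\omega^*}\geqslant\tfrac18(\mu/\Lambda)^{2r}-\Lambda\mu^{8r}\geqslant\mu^{3r}.\qedhere
\]
\end{proof}

By Cauchy's estimate, $\|R'(z)\|_{1,K}\leqslant\varepsilon$ for $|z|\leqslant1$. With $u=G_\omega(z)\delta_0$, we have $m_\omega'(z)=\langle u,(1-\pi_\omega(R'(z)))u\rangle$ and $\frac12\leqslant\|u\|\leqslant4$. Thus
\begin{equation}\label{eq:slope}
1/5\leqslant m_\omega'(z)\leqslant17.
\end{equation}
Since $B_\omega(-\frac12)>1$, we have $m_\omega(-\frac12)<1$, while $m_\omega(\frac12)>1$ by Lemma \ref{lemma:green}. Hence there is a unique $E(\omega)\in(-\frac12,\frac12)$ with $m_\omega(E(\omega))=1$. It depends continuously on $\omega$ by Lemma \ref{lemma:compare}(1). Set $E_*=E(\omega^*)$. By Lemma \ref{lemma:compare}(2) and \eqref{eq:slope},
\begin{equation}\label{eq:shift}
E(\omega)\leqslant E_*-\mu^{3r(\omega)}/17,
\end{equation}
with the convention $\mu^\infty=0$.

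\subsection{Location of the spectrum}
We now show that the set $\Sigma$ in Theorem \ref{thm:discrete} is closely approximated by the numbers $E(\omega)$.

\begin{proposition}\label{prop:upper}
For every $z\in\Sigma$, there is $\omega\in\cU$ with $|z-E(\omega)|\leqslant10\mu^{4r(\omega)}$.
\end{proposition}
\begin{proof}
Suppose that $z\in[-\frac12,\frac12]$ and no such $\omega$ exists. By \eqref{eq:slope}, we have $|1-m_\omega(z)|>2\mu^{4r(\omega)}$ for all $\omega\in\cU$. By compactness, there is also $c_1>0$ such that $|1-m_\omega(z)|\geqslant c_1$ on $\cU$.

Now let $\omega\in\Omega$ be arbitrary, and write $P=P_\omega$ and $G=G_\omega(z)$. Consider the symmetric matrix $J=1-PGP$, indexed by the wells of $\omega$. Let $d=(d_x)$ be its diagonal part and $O$ its off-diagonal part. For a well $x$, the translate $\omega^x=\omega\circ T^x$ lies in $\cU$, and $d_x=1-m_{\omega^x}(z)$. By Proposition \ref{prop:wells}(1), Lemma \ref{lemma:green} and \eqref{eq:tail},
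\[
\sum_y|O_{xy}|\leqslant\mu^{4r(\omega^x)}\leqslant|d_x|/2.
\]
Hence $|\langle O\xi,\xi\rangle|\leqslant\frac12\sum_x|d_x||\xi_x|^2$, that is, $|d|^{-1/2}O|d|^{-1/2}$ has norm at most $\frac12$. It follows that $J$ is invertible with $\|J^{-1}\|\leqslant2/c_1$. Then $\pi_\omega(A(z))=B_\omega(z)-P$ has the inverse $G+GPJ^{-1}PG$, whose norm is bounded independently of $\omega$. Therefore $z\notin\Sigma$.
\end{proof}

\begin{proposition}\label{prop:lower}
If $\omega\in\cU$ has sufficiently large finite depth $r$, then $\Sigma$ contains a point within distance $5\mu^{4r}$ of $E(\omega)$.
\end{proposition}
\begin{proof}
Put $E=E(\omega)$ and $\delta=5\mu^{4r}$. For large $r$, the number $E$ is close to $E_*$, so $[E-\delta,E+\delta]\subset[-\frac12,\frac12]$. Suppose that this interval is disjoint from $\Sigma$.

For non-real $z$ with $|z|\leqslant1$, the element $A(\operatorname{Re}z)$ is self-adjoint and
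\[
\|A(z)-A(\operatorname{Re}z)+i\operatorname{Im}z\|\leqslant\varepsilon|\operatorname{Im}z|.
\]
Thus $A(z)$ is invertible and $\|A(z)^{-1}\|\leqslant2/|\operatorname{Im}z|$. The function $(\delta^2-\zeta^2)A(E+\zeta)^{-1}$ is therefore holomorphic near the disc $|\zeta|\leqslant\delta$. On the boundary circle, $|\delta^2-\zeta^2|=2\delta|\operatorname{Im}\zeta|$, so its norm is at most $4\delta$. The maximum principle gives $\|A(E)^{-1}\|\leqslant4/\delta<\mu^{-4r}$.

On the other hand, $u=G_\omega(E)\delta_0$ satisfies $u(0)=1$ and $\pi_\omega(A(E))u=\delta_0-P_\omega u$. The right hand side is supported on the wells other than $0$, so its norm is at most $\mu^{4r}$ by Proposition \ref{prop:wells}(1) and \eqref{eq:tail}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
Choose configurations of finite depths tending to infinity. By Proposition \ref{prop:lower} and \eqref{eq:shift}, they give points of $\Sigma$ that are smaller than $E_*$ and converge to $E_*$.

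Let $z\in\Sigma\cap[E_*-\mu^{3k},E_*]$, and let $\omega$ be given by Proposition \ref{prop:upper}. If $r=r(\omega)<k$, then \eqref{eq:shift} implies
\[
z\leqslant E_*-\mu^{3r}/17+10\mu^{4r}<E_*-\mu^{3k},
\]
which is impossible. Hence $|z-E(\omega)|\leqslant10\mu^{4k}$. By Lemma \ref{lemma:count}, we can divide $\cU$ into at most $C_0^{5k}$ classes, within each of which Lemma \ref{lemma:compare}(1) applies. On each class, $E(\omega)$ varies by at most $5\Lambda\mu^{8k}\leqslant\mu^{4k}$. Consequently,
\[
\big|\Sigma\cap[E_*-\mu^{3k},E_*]\big|\leqslant22\,C_0^{5k}\mu^{4k}=22\,(C_0^5\mu)^k\,\mu^{3k}.
\]
Since $C_0^5\mu<1$, this proves the first assertion.

For the last assertion, consider the finitely presented metabelian group $\Gamma'=\Gamma\times\langle\tau\rangle$, where $\tau$ has order two. Put
\[
L'=\sum_{v\in S_V}\frac{1-\tau v}{2}+\mu\sum_{i=1}^6(2-\tau e_i-\tau e_i^{-1})+\frac{H+4}{2}(1-\tau)
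\]
and $c'=H+4+12\mu$. This is a weighted Laplacian on $\Gamma'$. The algebra $C_r^*(\Gamma')$ is the direct sum of two copies of $C_r^*(\Gamma)$, corresponding to $\tau=\pm1$, and both projections are contractive in the norm $\|\cdot\|_{1,K}$. For $\tau=1$, the element $L'-c'$ becomes $L-c'\leqslant-3$, so this summand contributes nothing to $\Sigma$. For $\tau=-1$, it becomes
\[
\sum_{v\in S_V}\frac{1+v}{2}+\mu\sum_{i=1}^6(e_i+e_i^{-1})=c-L,
\]
and the first assertion applies.
\end{proof}

\section{Realization by Riemannian metrics}\label{sec:manifold}

In this section, we prove Theorem \ref{thm:realize} and Theorem \ref{thm:main}. The approximation of finite graph Laplacians by Riemannian ones goes back to Colin de Verdi\`ere \cite{CdV}. We use Witten's deformation \cite{Witten}, the trial functions from the theory of metastability \cite{BEGK,HKN}, and exponential weights as in Combes--Thomas \cite{CT}. Until the proof of Theorem \ref{thm:realize} is complete, $\Gamma$ is an arbitrary finitely presented group and $L=\sum_{s\in S}c_s(2-s-s^{-1})$.

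\subsection{The manifold and the metrics}

\begin{geoset}
Choose a finite presentation of $\Gamma$ with generating set $S$. Form an orientable $n$-dimensional handlebody with one $0$-handle, a $1$-handle for each generator and a $2$-handle for each relator. Let $M$ be its double. Since $n\geqslant4$, the fundamental group of the boundary maps onto that of the handlebody, so $\pi_1(M)=\Gamma$. The handles in the second half of $M$ have index at least $2$.

Let $f\geqslant0$ be a self-indexing Morse function for this handle decomposition. Fix a metric $g_0$ with the following properties.
\begin{enumerate}
\item On a small Euclidean ball $B$ centered at the unique minimum, $f=|y|^2$.
\item Near the critical point of index one corresponding to $s\in S$, there are coordinates $(t,w)\in\R\times\R^{n-1}$ in which
\[
f=1-nt^2+|w|^2\quad\text{and}\quad g_0=c_s^{2/(n-2)}(dt^2+dw^2).
\]
\item $\dv\nabla f<0$ at every critical point other than the minimum.
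\end{enumerate}
At the points of index one, (3) follows from (2). At the others, it can be arranged because the Hessian has a negative direction. For small $h>0$, define
\[
g_h=e^{-\frac{2f}{(n-2)h}}g_0\quad\text{and}\quad d\nu=e^{-f/h}d\vol_{g_0}.
\]
We lift all these data to $\widetilde M$.
\end{geoset}

Gradients and their norms refer to $g_0$ unless otherwise indicated. The constants $C$ below are independent of $h$, and $o(\cdot)$ refers to $h\to0$. The Dirichlet form of $g_h$ is $\int|\nabla u|^2d\nu$, and $d\vol_{g_h}\leqslant d\nu$. For $X\subset\widetilde M$, we write
\[
\|u\|_X^2=\int_X(|u|^2+|\nabla u|^2)\,d\nu.
\]
Let $\cK$ be the space of $u\in H^1(\widetilde M)$ such that $\int_{\gamma B}u\,d\nu=0$ for every lift $\gamma B$ of $B$.

\begin{lemma}\label{lemma:poincare}
For small $h$ and all $u\in\cK$, we have $\int|u|^2d\nu\leqslant Ch\int|\nabla u|^2d\nu$.
\end{lemma}
\begin{proof}
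Integration by parts gives
\[
\int|\nabla u|^2d\nu=\int\big|\nabla(ue^{-f/2h})\big|^2d\vol_{g_0}+\int\Big(\frac{|\nabla f|^2}{4h^2}-\frac{\dv\nabla f}{2h}\Big)|u|^2d\nu.
\]
The expression in parentheses is at least $-C/h$ everywhere. By property (3), it is at least $1/(Ch)$ outside the balls $\gamma B$ when $h$ is small. The Poincar\'e inequality for a Gaussian measure restricted to a convex set \cite{BL} gives
\[
\int_{\gamma B}|u|^2d\nu\leqslant\frac h2\int_{\gamma B}|\nabla u|^2d\nu.
\]
Combining these estimates proves the lemma.
\end{proof}

\subsection{Trial functions}
Fix a small $\delta>0$, and let $U=\{f<1+\delta^2\}\subset\widetilde M$. In each lifted chart at a critical point of index one, call $U\cap\{|t|\leqslant\delta\}$ a \emph{neck}. By Morse theory, removing the middle discs $\{t=0\}$ of the necks divides $U$ into precompact components $U_\gamma\supset\gamma B$, indexed by $\gamma\in\Gamma$. For each $\gamma\in\Gamma$ and $s\in S$, there is one neck of type $s$ from $U_\gamma$ to $U_{\gamma s}$.

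Let $\zeta\geqslant0$ be a smooth even function, supported in $(-\delta,\delta)$ and equal to $1$ near $0$. Put
\[
Z_h=\int_\R e^{-nt^2/h}\zeta(t)\,dt,\qquad\theta(t)=Z_h^{-1}\int_{-\infty}^te^{-n\xi^2/h}\zeta(\xi)\,d\xi.
\]
Consider the smooth function on $U$ that equals $1$ on $U_1$ outside the necks, equals $\theta(\pm t)$ with the appropriate sign on the necks adjacent to $U_1$, and vanishes elsewhere. Multiply it by a fixed cut-off function of $f$ that equals $1$ for $f\leqslant1+\delta^2/3$ and $0$ for $f\geqslant1+2\delta^2/3$. Denote the result by $\chi_1$. It is supported in a compact set $X_1$ independent of $h$. Let $\chi_\gamma$ and $X_\gamma$ be the translates by $\gamma$. We set
\[
a=Z_h^{-1}(\pi h)^{(n-1)/2}e^{-1/h},\qquad\mathfrak m=\int\chi_1^2\,d\vol_{g_h},\qquad\kappa=a/\mathfrak m.
\]
Here $Z_h$ is comparable to $h^{1/2}$ and $\mathfrak m$ is comparable to $h^{n/2}$. In particular, $\kappa=o(\sqrt a)$.

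From now on, $g$ is any smooth metric on $M$ with
\begin{equation}\label{eq:open}
(1+a^2)^{-1}g_h<g<(1+a^2)g_h.
\end{equation}
For $|z|<b$, consider the symmetric bilinear form on $H^1(\widetilde M)$ given by
\[
\fq_z(u,u')=\int\big(g(du,du')-\kappa z\,uu'\big)\,d\vol_g.
\]
Replacing $g$ by $g_h$ changes the integrand by at most $Ca^2(|\nabla u||\nabla u'|+|u||u'|)\,d\nu$. This error is negligible in the next two lemmas, whose estimates are uniform in $g$ and $z$.

\begin{lemma}\label{lemma:trial}
Write $(L-z)(\gamma)$ for the coefficient of $\gamma$ in $L-z$.
\begin{enumerate}
\item We have $\fq_z(\chi_1,\chi_\gamma)=a\big((L-z)(\gamma)+o(1)\big)$, and $\fq_z(\chi_1,\chi_\gamma)=0$ for $\gamma$ outside a fixed finite set.
\item For all $u\in H^1(\widetilde M)$ and $\gamma\in\Gamma$, we have $|\fq_z(\chi_\gamma,u)|\leqslant o(\sqrt a)\,\|u\|_{X_\gamma}$.
\end{enumerate}
\end{lemma}
\begin{proof}
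The first two derivatives of $\chi_1$ are bounded by a power of $1/h$. Hence the region $\{f\geqslant1+\delta^2/3\}$ contributes $o(a)$ to each $\nu$-integral below. On a neck of type $s$,
\[
\int|\nabla\theta|^2d\nu=c_sZ_h^{-2}e^{-1/h}\int\zeta(t)^2e^{-(nt^2+|w|^2)/h}\,dt\,dw=c_sa\,(1+o(1)).
\]
Since $\theta(-t)=1-\theta(t)$, summing over the necks gives
\[
\int\langle\nabla\chi_1,\nabla\chi_\gamma\rangle\,d\nu=a\,(L(\gamma)+o(1)).
\]
For $\gamma\ne1$, the function $\chi_1\chi_\gamma$ is supported in the necks, where $f$ is bounded away from zero. Its integral against $d\vol_{g_h}$ is therefore $o(\mathfrak m)$. This proves (1).

Put $\mathcal L=-e^{f/h}\dv(e^{-f/h}\nabla\,\cdot\,)$. On a neck of type $s$, we have
\[
\mathcal L\theta=-c_s^{-2/(n-2)}Z_h^{-1}e^{-nt^2/h}\zeta'(t).
\]
Thus $|\mathcal L\theta|^2e^{-f/h}\leqslant Ch^{-1}\zeta'(t)^2e^{-(1+nt^2)/h}$. Since $\zeta'$ vanishes near $0$, it follows that $\int|\mathcal L\chi_\gamma|^2d\nu=o(a)$. Now (2) follows from the identity
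\[
\int\langle\nabla\chi_\gamma,\nabla u\rangle\,d\nu=\int(\mathcal L\chi_\gamma)\,u\,d\nu,
\]
the Cauchy--Schwarz inequality and $\kappa=o(\sqrt a)$.
\end{proof}

\begin{lemma}\label{lemma:coercive}
Given $C_1>0$, the following holds for all sufficiently small $h$. If $\varphi$ is a bounded real $C_1$-Lipschitz function on $\widetilde M$ that is constant on each $\gamma B$, then
\[
\operatorname{Re}\fq_z(u,e^{2\varphi}\bar u)\geqslant\frac12\int e^{2\varphi}(|u|^2+|\nabla u|^2)\,d\nu\quad\text{for all }u\in\cK.
\]
\end{lemma}
\begin{proof}
Put $I=\int e^{2\varphi}|\nabla u|^2d\nu$. Applying Lemma \ref{lemma:poincare} to $e^\varphi u\in\cK$, we get
\[
\int e^{2\varphi}|u|^2d\nu\leqslant2Ch\Big(I+C_1^2\int e^{2\varphi}|u|^2d\nu\Big).
\]
Hence $\int e^{2\varphi}|u|^2d\nu\leqslant4ChI$ for small $h$. Expanding $\nabla(e^{2\varphi}\bar u)$, we find that $\fq_z(u,e^{2\varphi}\bar u)=(1+O(\sqrt h))I$, and the lemma follows.
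\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
By Lemma \ref{lemma:coercive} with $\varphi=0$ and the Lax--Milgram theorem, there is a unique $\eta=\eta(z)\in\cK$ such that
\[
\fq_z(\eta,u)=\fq_z(\chi_1,u)\quad\text{for all }u\in\cK.
\]
It depends holomorphically on $z$.

Fix $K'>K+\log(2\#S+1)$. Using a $\Gamma$-equivariant partition of unity, choose a Lipschitz function $\varphi_0\geqslant0$, independent of $h$, which equals $\ell(\gamma)$ on $\gamma B$. Then $|\varphi_0-\ell(\gamma)|\leqslant C$ on $X_\gamma$. For $j\geqslant1$, put $\varphi=K'\min(\varphi_0,j)$ and take $u=e^{2\varphi}\bar\eta$ above. Lemmas \ref{lemma:trial}(2) and \ref{lemma:coercive} give
\[
\int e^{2\varphi}(|\eta|^2+|\nabla\eta|^2)\,d\nu=o(a),
\]
uniformly in $j$. Letting $j\to\infty$, we obtain $\|\eta\|_{X_\gamma}\leqslant o(\sqrt a)\,e^{-K'\ell(\gamma)}$. Another application of Lemma \ref{lemma:trial}(2) shows that
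\[
|\fq_z(\eta,\chi_\gamma)|\leqslant o(a)\,e^{-K'\ell(\gamma)}.
\]
Define $F_z(\gamma)=a^{-1}\fq_z(\chi_1-\eta,\chi_\gamma)$. By Lemma \ref{lemma:trial}(1) and the choice of $K'$, we have
\[
F_z=L-z+R(z),\qquad\sup_{|z|<b}\|R(z)\|_{1,K}=o(1),
\]
where $R$ is holomorphic. Fix $h$ so small that this supremum is at most $\varepsilon$ for all $g$ satisfying \eqref{eq:open}. These metrics form a nonempty $C^0$-open set.

Now let $z$ be real. The map
\[
l^2(\Gamma)\oplus\cK\to H^1(\widetilde M),\qquad(\xi,u)\mapsto\sum_\gamma\xi_\gamma\chi_\gamma+u,
\]
is an isomorphism, since $\xi_\gamma$ is recovered as the $\nu$-average over $\gamma B$. In this decomposition, the block of $\fq_z$ on $\cK$ is invertible, and its Schur complement is the real symmetric matrix $(aF_z(\gamma^{-1}\gamma'))_{\gamma,\gamma'}$. In particular, $R$ is $(K,\varepsilon)$-small. Finally, $\kappa z\notin\spec(\widetilde\Delta_g)$ if and only if $\fq_z$ induces an isomorphism from $H^1(\widetilde M)$ to its dual. This holds if and only if the Schur complement is invertible on $l^2(\Gamma)$, that is, if and only if $F_z$ is invertible in $C_r^*(\Gamma)$.
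\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Gamma,L,c,K,\varepsilon$ from the last assertion of Theorem \ref{thm:discrete}, and apply Theorem \ref{thm:realize} with $b=c+2$. For each of the resulting metrics $g$, the map $z\mapsto R(c+z)$ is $(K,\varepsilon)$-small on $\{|z|<2\}$. For $z\in[-\frac12,\frac12]$, the number $\kappa(c+z)$ lies in $\spec(\widetilde\Delta_g)$ if and only if $L-c-z+R(c+z)$ is not invertible. Hence (1) and (2) hold with $\lambda_*=\kappa(c+E_*)$.

If $\spec(\widetilde\Delta_g)$ had only finitely many gaps in $[0,\lambda_*]$, then by (1) it would contain an interval $[\lambda_*-\delta,\lambda_*]$ with $\delta>0$. This contradicts (2).
\end{proof}

\begin{remark}\label{rk:low}
If $\dim M\leqslant3$, then $M$ has a finite orientable cover with torsion-free fundamental group. This group satisfies the Baum--Connes conjecture; in dimension three, this follows from \cite{MOP} and geometrization. By Atiyah's $L^2$-index theorem, the traces of projections over its reduced $C^*$-algebra are integers. Hence $\spec(\widetilde\Delta_g)$ has band structure for every metric $g$ by \cite{BruningSunada}.
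\end{remark}

\begin{thebibliography}{99}

\bibitem{ABY} A.~Avila, J.~Bochi and J.-C.~Yoccoz, \emph{Uniformly hyperbolic finite-valued $\mathrm{SL}(2,\R)$-cocycles}, Comment. Math. Helv. \textbf{85} (2010), 813--884.

\bibitem{Baumslag} G.~Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. \textbf{35} (1972), 61--62.

\bibitem{BieriStrebel} R.~Bieri and R.~Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. (3) \textbf{41} (1980), 439--464.

\bibitem{BEGK} A.~Bovier, M.~Eckhoff, V.~Gayrard and M.~Klein, \emph{Metastability in reversible diffusion processes I}, J. Eur. Math. Soc. \textbf{6} (2004), 399--424.

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

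\bibitem{BruningSunada} J.~Br\"uning and T.~Sunada, \emph{On the spectrum of periodic elliptic operators}, Nagoya Math. J. \textbf{126} (1992), 159--171.

\bibitem{CdV} Y.~Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987), 599--615.

\bibitem{CT} J.~M.~Combes and L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

\bibitem{GLSZ} R.~Grigorchuk, P.~Linnell, T.~Schick and A.~\.Zuk, \emph{On a question of Atiyah}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331} (2000), 663--668.

\bibitem{GS} R.~Grigorchuk and B.~Simanek, \emph{Spectra of Cayley graphs of the lamplighter group and random Schr\"odinger operators}, Trans. Amer. Math. Soc. \textbf{374} (2021), 2421--2445.

\bibitem{HKN} B.~Helffer, M.~Klein and F.~Nier, \emph{Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach}, Mat. Contemp. \textbf{26} (2004), 41--85.

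\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, \emph{Semi-classical analysis for Harper's equation III: Cantor structure of the spectrum}, M\'em. Soc. Math. France \textbf{39} (1989), 1--124.

\bibitem{Ledrappier} F.~Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et m\'elangeant}, C. R. Acad. Sci. Paris S\'er. A \textbf{287} (1978), 561--563.

\bibitem{LledoPost} F.~Lled\'o and O.~Post, \emph{Existence of spectral gaps, covering manifolds and residually finite groups}, Rev. Math. Phys. \textbf{20} (2008), 199--231.

\bibitem{Lott} J.~Lott, \emph{On the spectrum of a finite-volume negatively-curved manifold}, Amer. J. Math. \textbf{123} (2001), 185--205.

\bibitem{MOP} M.~Matthey, H.~Oyono-Oyono and W.~Pitsch, \emph{Homotopy invariance of higher signatures and $3$-manifold groups}, Bull. Soc. Math. France \textbf{136} (2008), 1--25.

\bibitem{Post} O.~Post, \emph{Periodic manifolds with spectral gaps}, J. Differential Equations \textbf{187} (2003), 23--45.

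\bibitem{SchoenTran} R.~Schoen and H.~Tran, \emph{Complete manifolds with bounded curvature and spectral gaps}, J. Differential Equations \textbf{261} (2016), 2584--2606.

\bibitem{Sunada} T.~Sunada, \emph{Group $C^*$-algebras and the spectrum of a periodic Schr\"odinger operator on a manifold}, Canad. J. Math. \textbf{44} (1992), 180--193.

\bibitem{Witten} E.~Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. \textbf{17} (1982), 661--692.

\end{thebibliography}

\end{document}
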